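\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat\ZZ}
\newcommand{\OO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calP}{\mathcal P}
\newcommand{\calU}{\mathcal U}
\newcommand{\scrF}{\mathscr F}
\newcommand{\scrG}{\mathscr G}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\kbar}{\overline k}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\FFbar}{\overline{\FF}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
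\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Hilbert's irreducibility theorem on arbitrary product sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hilbert's irreducibility theorem for specializations taken from a product of arbitrary finite sets, each containing at least $K$ numbers and having height at most $B$. If the geometric Galois group is generated by inertia along divisors that involve two or more variables, then the proportion of exceptional specializations is $O(K^{-1/2}\log B)$. The exponent is best possible, and the bound contains the theorem of Cohen and Serre for boxes. For an arbitrary polynomial, we show that the only obstruction on all but extremely sparse product sets comes from extensions in one variable. We give applications to random polynomials and to the adelic Galois representations of elliptic curves.
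\end{abstract}

\maketitle

\section{Introduction}
The Schwartz--Zippel lemma says that a hypersurface contains few points of a large product set $A_1\times\cdots\times A_n$, whatever the sets $A_i$ may be. This paper gives an analogue for the exceptional set in Hilbert's irreducibility theorem (HIT). The sets $A_i$ need not have any structure, and nothing is assumed about their distribution in residue classes. They only have to be large compared with the \emph{logarithm} of their height.

The results for general polynomials are stated in \S\ref{SS:HIT}, and a more precise version is given in \S\ref{S:main}. In \S\ref{SS:random} and \S\ref{SS:EC} we apply them to the two problems studied by Zywina in \cite{Zy}: the Galois group of a random polynomial, and the Galois action on the torsion points of elliptic curves in a family.

\subsection{Specializing on a product set}\label{SS:HIT}
Let $k$ be a number field and let $T=(T_1,\ldots,T_n)$ be independent variables. Take a monic irreducible $f(x,T)\in k(T)[x]$, with splitting field $L$ and Galois group $G=\Gal(L/k(T))$. The \emph{geometric} Galois group $G^g$ is the subgroup fixing $L\cap\kbar$. Write $\Omega_f$ for the set of $t\in k^n$ such that $f(x,t)$ is undefined or inseparable. For any other $t$, the Galois group of $f(x,t)$ over $k$ is a subgroup $G_t$ of $G$, well defined up to conjugacy.

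HIT asserts that $G_t=G$ for most $t$. Its standard quantitative form concerns boxes. For $t\in\OO_k^n$, let $\norm t$ be the largest absolute value of a complex conjugate of a coordinate of $t$.

\begin{thm}[Cohen \cite{Co}, Serre {\cite[\S13]{Se2}}]\label{T:CS}
For $B\geq3$,
\[
|\{t\in\OO_k^n-\Omega_f:\norm t\leq B,\ G_t\neq G\}|\ll_{f,k}B^{[k:\QQ](n-1/2)}\log B.
\]
\end{thm}

This has been refined by Zywina \cite{Zy} with the larger sieve, and by Castillo and Dietmann \cite{CD} with the determinant method. See \cite{BCSSV} for recent work on the projective problem and \cite{BPW} for a survey. These results count the exceptions among \emph{all} points of bounded height, so they give no information on a sparse subset. For instance, $x^2-T_1-T_2$ has about $B^{3/2}$ exceptional specializations in $[1,B]^2$, which is enough to cover $A\times A$ once $|A|$ is somewhat smaller than $B^{3/4}$.

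For the rest of the introduction, $K\geq2$ and $B\geq3$ are real numbers and
\begin{equation}\label{E:A}
\calA=A_1\times\cdots\times A_n,\qquad A_i\subseteq\{a\in k:H(a)\leq B\},\qquad |A_i|\geq K,
\end{equation}
where $H$ is the absolute multiplicative height.

HIT can fail on such a set. If each $A_i$ consists of squares, then every specialization of $x^2-T_1$, or of $x^2-T_1T_2$, is reducible. In both examples the ramification is along hyperplanes of the form $T_i=c$. Call an irreducible polynomial in $k[T]$ \emph{mixed} if it involves at least two of the variables, and define
\[
G^\circ:=\text{the subgroup of $G$ generated by the inertia groups above all mixed primes of $k[T]$}.
\]
This is a normal subgroup of $G$ contained in $G^g$. Since $\AA^n_{\kbar}$ is simply connected, $G^g$ is generated by the inertia groups above \emph{all} irreducible polynomials. Hence $G^\circ=G^g$ whenever every ramified prime is mixed. This holds, for example, if $f\in k[x,T]$ and no irreducible factor of its discriminant is a polynomial in a single variable.

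Our main result is that the bound of Cohen and Serre then holds on every product set.

\begin{thm}\label{T:sharp}
Suppose that $G^\circ=G^g$. For every $\calA$ as in \eqref{E:A},
\[
\frac{|\{t\in\calA-\Omega_f:G_t\neq G\}|}{|\calA|}\ll_{f,k}\frac{\log B}{K^{1/2}}.
\]
\end{thm}

Thus HIT holds for almost all $t\in\calA$ as soon as $K/(\log B)^2\to\infty$. The exponent $1/2$ is best possible for each $n\geq2$, as one sees from $f=x^2-(T_1+\cdots+T_n)$ and $A_i=\{1,\ldots,K\}$.

Theorem~\ref{T:sharp} implies Theorem~\ref{T:CS} for every $f$. Indeed, all ramified primes of the polynomial $f(x,T+T')$ in $2n$ parameters are mixed. Apply Theorem~\ref{T:sharp} to it with each factor equal to $\{a\in\OO_k:\norm a\leq2B\}$, so that $K\asymp B^{[k:\QQ]}$, and note that each $t$ with $\norm t\leq B$ arises as a sum in $\gg K^n$ ways.

Now let $f$ be arbitrary. In characteristic zero the geometric fundamental group of a product of curves is the product of their fundamental groups. So the fixed field of $G^\circ$ is the largest subfield of $L$ that lies in a compositum of algebraic extensions of the one-variable fields $k(T_1),\ldots,k(T_n)$. Our second result says that this subfield is the only obstruction to HIT on $\calA$.

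\begin{thm}\label{T:general}
For every $f$ there is a constant $c>0$ such that, for every $\calA$ as in \eqref{E:A},
\[
\frac{|\{t\in\calA-\Omega_f:G_t\not\supseteq G^\circ\}|}{|\calA|}\ll_{f,k}K^{-c/\log\lambda},
\qquad\text{where }\lambda=2+\frac{\log B}{\log K}.
\]
\end{thm}

This saves a fixed power of $K$ when $K\geq B^\varepsilon$, and it tends to $0$ whenever $\log K/\log\log B\to\infty$.

\begin{remark}
We do not claim that the saving in Theorem~\ref{T:general} is optimal, and we have not removed the dependence on $B$ from either theorem. Any bound tending to $0$ with $K$ alone would show that there are no arbitrarily large sets of integers $A_1,A_2$ with $A_1+A_2$ contained in the squares. That problem goes back to Euler and is tied to the uniformity conjecture for rational points on curves; see \cite{AABL}.
\end{remark}

Theorem~\ref{T:sharp} also has consequences in one variable. Recall that a subset of $k$ is \emph{thin} if, apart from finitely many elements, it is covered by finitely many sets $\{t:f(x,t)\text{ has a root in }k\}$ with $f\in k(T_1)[x]$ irreducible of degree at least $2$.

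\begin{cor}\label{C:thin}
Let $\Omega\subseteq k$ be thin, and let $A\subseteq k$ be a set of elements of height at most $B$. Then
\[
|\{(a,a')\in A^2:a+a'\in\Omega\}|\ll_\Omega|A|^{3/2}\log B.
\]
If $A\subseteq\Omega$, then $|A+A|\gg_\Omega|A|^{3/2}/\log B$.
\end{cor}
\begin{proof}
For the first bound, apply Theorem~\ref{T:sharp} to the polynomials $f(x,T_1+T_2)$. If $A\subseteq\Omega$, then applying it to $f(x,T_1+T_2-T_3)$ shows that $a_1+a_2-a_3=a_4$ has $O(|A|^{5/2}\log B)$ solutions in $A$. The second bound follows by Cauchy--Schwarz.
\end{proof}

The closest earlier results that we know concern the squares in the extreme case where \emph{every} sum is exceptional. Rivat, S\'ark\"ozy and Stewart \cite{RSS} and Gyarmati \cite{Gy} showed that this forces $K\ll\log B$. The pairing of the larger sieve with a bilinear character sum goes back to this line of work.

\subsection{Random polynomials}\label{SS:random}
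Take $n\geq2$ and $f=x^n+T_1x^{n-1}+\cdots+T_n$. Here $G=S_n$, and the discriminant is irreducible and mixed. Theorem~\ref{T:sharp} gives the following.

\begin{cor}\label{C:vdW}
Let $A$ be any set of integers in $[-B,B]$. The number of monic polynomials of degree $n$ with their other coefficients in $A$, and with Galois group different from $S_n$, is $O_n(|A|^{n-1/2}\log B)$.
\end{cor}

For the full interval this is Gallagher's bound \cite{Ga2}. In that case much more is known: Bhargava \cite{Bh} proved van der Waerden's conjecture that the count is $O_n(B^{n-1})$, and the strong form of the conjecture is treated in \cite{ACD}. Corollary~\ref{C:vdW} does not recover Bhargava's exponent. On the other hand, the bound $O_n(B^{n-1})$ is trivial for $|A|\leq B^{1-1/n}$, while the corollary is non-trivial down to a large multiple of $(\log B)^2$.

Arbitrary coefficient sets were considered by Pham and Xu \cite{PX}. They bound the probability of \emph{reducibility} in terms of the number of divisors of the constant coefficient. Their bound is stronger than ours when there are few divisors, but it does not determine the Galois group.

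\begin{example}
Let $A=\{2^a3^b5^c:0\leq a,b,c<R\}$. Then $|A|=R^3$ and $\log B\ll R$. So all but a proportion $O_n(R^{-1/2})$ of the polynomials in Corollary~\ref{C:vdW} have Galois group $S_n$.
\end{example}

\begin{example}
Let $f$ be the characteristic polynomial of the generic $m\times m$ matrix, where $m\geq2$. Companion matrices show that $G=S_m$. Prescribing one entry does not force a repeated eigenvalue, so every irreducible factor of the discriminant is mixed. Hence a matrix with independent entries, uniform on any $A\subseteq\ZZ\cap[-B,B]$, has characteristic polynomial with Galois group $S_m$ with probability $1-O_m(|A|^{-1/2}\log B)$.
\end{example}

\subsection{Torsion points of elliptic curves}\label{SS:EC}
Let $E$ be an elliptic curve over $k(T)$ with non-constant $j$-invariant, given by
\[
y^2=x^3+a(T)x+b(T),\qquad a,b\in k[T].
\]
Put $D=4a^3+27b^2$. The torsion points of $E$ give a Galois representation $\rho_E$ with values in $\GL_2(\Zhat)$; let $\calH_E$ be its image. When $D(t)\neq0$, the specialized curve $E_t/k$ has a representation $\rho_{E_t}$ whose image lies in $\calH_E$ up to conjugacy. Write $[\calH_E,\calH_E]$ for the closed commutator subgroup, which is open in $\SL_2(\Zhat)$, and $k^{\rm ab}$ for the maximal abelian extension of $k$.

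\begin{thm}\label{T:EC}
Suppose that every irreducible factor of $D$ is mixed. There is an absolute constant $\gamma$ such that, for every $\calA$ as in \eqref{E:A}, all but a proportion $O_{E,k}(K^{-1/2}(\log B)^\gamma)$ of the points $t\in\calA$ satisfy $D(t)\neq0$ and
\[
\rho_{E_t}(\Gal(\kbar/k^{\rm ab}))=[\calH_E,\calH_E].
\]
If $k=\QQ$, then for these $t$ the index of $\rho_{E_t}(\Gal(\Qbar/\QQ))$ in $\calH_E$ equals the index of $[\calH_E,\calH_E]$ in $\calH_E\cap\SL_2(\Zhat)$.
\end{thm}

For $y^2=x^3+T_1x+T_2$ over $\QQ$, one has $\calH_E=\GL_2(\Zhat)$ and the index is $2$. A curve over $\QQ$ whose adelic image has this index is called a \emph{Serre curve}.

\begin{cor}
Let $A_1,A_2\subseteq\ZZ\cap[-B,B]$ be any sets with at least $K$ elements. Then $y^2=x^3+ax+b$ is a Serre curve for all but a proportion $O(K^{-1/2}(\log B)^\gamma)$ of the pairs $(a,b)\in A_1\times A_2$.
\end{cor}

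For coefficients in a box, Duke \cite{Du} proved that almost all curves have surjective representations modulo every prime, and Jones \cite{Jo} proved that almost all are Serre curves. Zywina \cite{Zy} treated general families, again with parameters in a box, and there no condition on $D$ is needed.

\subsection{Overview}
The main version of our bound is stated in \S\ref{S:main}, along with a Chebotarev theorem that holds in mean square over any product set. To prove the latter we freeze all but two variables and expand the square, as in Heath-Brown's square sieve \cite{HB}. This produces a bilinear form for each pair of primes.

A given set may be badly distributed modulo a given pair of primes. However, Gallagher's argument \cite{Ga1} bounds the $L^2$-norm of its distribution on average over the pairs (\S\ref{S:sieve}). Nothing more is needed from the sets, provided that the matrix of Frobenius traces over $\FF_q$ has operator norm $O(q^{1/2})$. We prove this in \S\ref{S:equi}, and this is where mixed ramification is used. The two estimates are combined in \S\ref{S:proof}. Theorem~\ref{T:general} is proved in \S\ref{S:general} by a different argument, and Theorem~\ref{T:EC} is proved in \S\ref{S:EC}.

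\subsection*{Notation}
A non-zero prime ideal $\p$ of $\OO_k$ has residue field $\FF_\p$, of cardinality $N(\p)$. For a complex matrix $M$, we write $M^*$ for the adjoint and $\norm M$ for the $\ell^2$ operator norm. Over a finite field, ``sheaf'' means constructible $\Qbar_\ell$-sheaf, with $\ell$ different from the characteristic. We fix an isomorphism $\Qbar_\ell\cong\CC$, and Frobenius elements are geometric. Implicit constants never depend on $B$, on $K$, or on the sets $A_i$.

\section{Main version}\label{S:main}

\subsection{Set-up}\label{SS:setup}
Fix a non-zero $\Delta\in\OO_k[T]$ that is squarefree in $k[T]$, and let $U\subseteq\AA^n_k$ be the open set $\Delta\neq0$. Let
\[
\rho\colon\pi_1(U)\to G
\]
be a continuous surjection onto a finite group. It defines a Galois extension $L/k(T)$ with group $G$, and hence a subgroup $G^\circ$. A point $t\in U(k)$ gives a homomorphism $\Gal(\kbar/k)\to\pi_1(U)\to G$, whose image is $G_t$. The situation of \S\ref{SS:HIT} is recovered by choosing $\Delta$ so that $f$ is defined and separable on $U$.

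Choose a finite set $S$ of primes of $k$ such that $\rho$ factors through $\pi_1(\calU)$, where
\[
\OO=\OO_{k,S}[1/|G|]\qquad\text{and}\qquad\calU=\Spec\OO[T,1/\Delta].
\]
A maximal ideal $\p$ of $\OO$ is \emph{good} for $t\in k^n$ if $t$ is $\p$-integral and $\Delta(t)$ is a unit at $\p$. For a class function $\phi$ on $G$, put
\[
\phi_\p(t)=\phi(\rho(\Frob_{t\bmod\p}))
\]
if $\p$ is good for $t$, and $\phi_\p(t)=0$ otherwise. In the first case the class $\rho(\Frob_{t\bmod\p})$ meets $G_t$.

It costs nothing to replace sets by measures. An \emph{$(\eta,B)$-variable} is a random element of $\{a\in k:H(a)\leq B\}$ that takes no value with probability greater than $\eta$. Here $0<\eta\leq1$ and $B\geq3$. From now on, $t=(t_1,\ldots,t_n)$ has independent coordinates, each an $(\eta,B)$-variable. The uniform measure on \eqref{E:A} is an example with $\eta=1/K$.

\subsection{Statements}
In the next two theorems the implicit constants depend only on $k$, $n$, $\Delta$ and $S$. In particular they do not depend on $G$.

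\begin{thm}\label{T:main}
Let $C\subseteq G$ be a union of conjugacy classes, and suppose that
\[
\delta:=\max_{g\in G}\frac{|C\cap gG^\circ|}{|G^\circ|}<1.
\]
Then
\[
\Pr\big(t\in U(k)\text{ and }G_t\subseteq C\big)\ll\frac{|G|}{1-\delta}\,\eta^{1/2}\log B.
\]
\end{thm}

We will deduce this from the following estimate.

\begin{thm}\label{T:Cheb}
Let $\chi$ be an irreducible character of $G$ whose kernel does not contain $G^\circ$. Let $Q\geq2$, and let $\calP$ be any set of maximal ideals of $\OO$ with $Q<N(\p)\leq2Q$. Then
\[
\EE\Big|\sum_{\p\in\calP}\chi_\p(t)\Big|^2\ll\chi(1)^2\Big(|\calP|+\eta Q|\calP|^2+Q\Big(\frac{\log B}{\log Q}\Big)^2\Big).
\]
\end{thm}

For $Q\leq\eta^{-1/2}\log B$ the right side is $O(\chi(1)^2Q(\log B)^2)$. So in this range the sum over primes has square-root cancellation on average.

\section{A bilinear larger sieve}\label{S:sieve}
We begin with two standard facts.

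\begin{lemma}\label{L:basic}
Let $F\in k[X_1,\ldots,X_m]$ be non-zero.
\begin{enumerate}
\item[(i)] If $a_1,\ldots,a_m$ are independent $(\eta,B)$-variables, then $\Pr(F(a)=0)\leq\eta\deg F$.
\item[(ii)] Suppose that $a\in k^m$ has coordinates of height at most $B$ and that $F(a)\neq0$. For $Q\geq2$, there are $O_{F,k}(\log B/\log Q)$ primes $\p$ with $N(\p)>Q$ at which $a$ is not integral or $F(a)$ is not a unit.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the Schwartz--Zippel lemma. If $F$ has degree $e$ in $X_m$, then by induction its leading coefficient vanishes with probability at most $\eta(\deg F-e)$, and otherwise at most $e$ values of $a_m$ are roots.

For (ii), each $\alpha\in k^\times$ satisfies $\sum_{\ord_\p(\alpha)\neq0}\log N(\p)\leq2[k:\QQ]\log H(\alpha)$. Apply this to the non-zero $a_i$ and to $F(a)$, whose height is at most $B^{O(1)}$.
\end{proof}

If $M_\p$ is a matrix with rows and columns indexed by $\FF_\p$, we view it as a function on $k^2$ by reduction modulo $\p$. It takes the value $0$ at pairs that are not $\p$-integral.

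\begin{prop}\label{P:sieve}
Let $x$ and $y$ be independent $(\eta,B)$-variables, and let $\calP$ be a finite set of primes with $N(\p)>Q\geq2$. For each $\p\in\calP$, let $M_\p$ be a matrix as above, with entries of absolute value at most $1$ and with $\norm{M_\p}\leq\Lambda$. Then
\[
\EE\Big|\sum_{\p\in\calP}M_\p(x,y)\Big|^2\ll_k|\calP|+\Lambda^2\Big(\eta|\calP|^2+\Big(\frac{\log B}{\log Q}\Big)^2\Big).
\]
\end{prop}
\begin{proof}
Expand the square. The diagonal terms contribute at most $|\calP|$. For $\p\neq\q$ and $u\in\FF_\p\times\FF_\q$, let $\mu_{\p\q}(u)$ be the probability that $x$ is integral at both primes and reduces to $u$. Define $\nu_{\p\q}$ in the same way from $y$. By independence, $\EE\,M_\p(x,y)\overline{M_\q(x,y)}$ is the bilinear form with matrix $M_\p\otimes\overline{M_\q}$ evaluated at $(\mu_{\p\q},\nu_{\p\q})$. This matrix has norm at most $\Lambda^2$, so
\begin{equation}\label{E:offdiag}
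\big|\EE\,M_\p(x,y)\overline{M_\q(x,y)}\big|\leq\frac{\Lambda^2}{2}\sum_u\big(\mu_{\p\q}(u)^2+\nu_{\p\q}(u)^2\big).
\end{equation}
Let $x'$ be an independent copy of $x$, and let $\omega$ be the number of $\p\in\calP$ with $\ord_\p(x-x')>0$. The sum $\sum_u\mu_{\p\q}(u)^2$ is at most the probability that both $\p$ and $\q$ are counted by $\omega$. We have $x=x'$ with probability at most $\eta$, and otherwise $\omega\ll\log B/\log Q$ by Lemma~\ref{L:basic}(ii). Therefore
\[
\sum_{\p\neq\q}\sum_u\mu_{\p\q}(u)^2\leq\EE\,\omega^2\ll\eta|\calP|^2+\Big(\frac{\log B}{\log Q}\Big)^2.
\]
The same holds for $\nu$. Now sum \eqref{E:offdiag} over $\p\neq\q$.
\end{proof}

\section{Equidistribution}\label{S:equi}
The model for this section is the matrix of Legendre symbols $\big(\frac{x+y}{p}\big)$, which has norm $p^{1/2}$. For a general trace function over $\FF_q$, counting four-cycles as in Tao's algebraic regularity lemma \cite{Ta} gives a norm of $O(q^{3/4})$. For kernels of the form $\tau(xy^{-1})$ on a group, Pillay and Stonestrom \cite{PiS} obtain a square-root saving. We need that saving for a general kernel, with control of the rank, so we give a full proof. The two preliminary lemmas use methods of Katz: the first follows \cite{Ka2}, and the second is a form of the orthogonality relations of \cite[Chapter~1]{Ka3}.

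\subsection{Betti numbers and weights}
Let $p$ be the characteristic of $\FF_q$. Call a lisse sheaf \emph{admissible} if it becomes constant on a torsor under a finite group of order prime to $p$. Such a sheaf is pure of weight $0$. Admissibility is preserved by duals, pullbacks and tensor products.

\begin{lemma}\label{L:Betti}
Let $W\subseteq\AA^N_{\FFbar_q}$ be smooth of pure dimension $D$, and defined by $s$ equations of degree at most $d$, where $d\geq1$. If $\scrG$ is admissible of rank $r$ on $W$, then
\[
\sum_i\dim H^i_c(W,\scrG)\leq2^{D+1}(4d+9)^{N+s+D}\,r.
\]
\end{lemma}
\begin{proof}
We use three known results.
\begin{enumerate}
\item[(a)] The Euler characteristic satisfies $|\chi_c(W,\Qbar_\ell)|\leq(4d+9)^{N+s}$. This is due to Bombieri \cite{Bo}; see also \cite{Ka2}.
\item[(b)] For admissible $\scrG$, we have $\chi_c(W,\scrG)=r\,\chi_c(W,\Qbar_\ell)$. This is due to Deligne; see \cite[\S2]{Il}.
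\item[(c)] For a general hyperplane $\Pi$, the section $W\cap\Pi$ is smooth of pure dimension $D-1$, and the restriction $H^i(W,\scrG^\vee)\to H^i(W\cap\Pi,\scrG^\vee)$ is injective for $i<D$. This is Bertini's theorem together with the affine weak Lefschetz theorem \cite[3.4.1]{Ka1}.
\end{enumerate}
Put $h^i=\dim H^i(W,\scrG^\vee)$. By Poincar\'e duality the sum to be bounded is $\sigma(W):=\sum_ih^i$. As $W$ is affine, $h^i=0$ for $i>D$. So for $D\geq1$,
\[
\sigma(W)\leq|\chi_c(W,\scrG)|+2\sum_{i<D}h^i\leq|\chi_c(W,\scrG)|+2\sigma(W\cap\Pi),
\]
while $\sigma=\chi_c$ in dimension $0$. Iterate this inequality. Each section that occurs is defined by at most $s+D$ equations, so (a) and (b) bound its Euler characteristic by $(4d+9)^{N+s+D}r$. The coefficients sum to $1+2+\cdots+2^D<2^{D+1}$.
\end{proof}

\begin{lemma}\label{L:integer}
Let $X$ be a variety over $\FF_q$. Fix a $\ZZ$-linear combination of sheaves on $X$ that are mixed with integer weights, in the sense of \cite{De}, and let $\tau_e$ be its trace function on $X(\FF_{q^e})$. Then
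\[
\limsup_{e\to\infty}\frac{1}{e}\log_q\sum_{u\in X(\FF_{q^e})}|\tau_e(u)|^2
\]
is an integer or $-\infty$.
\end{lemma}
\begin{proof}
For a finite stratification of $X$, this quantity is the maximum of the corresponding quantities for the strata. So we may assume that $X$ is smooth and connected of dimension $D$, and that the sheaves are lisse. After passing to irreducible constituents and cancelling, $\tau_e$ is the trace function of $\sum_an_a\scrG_a$. Here the $n_a$ are non-zero integers, and the $\scrG_a$ are pairwise non-isomorphic irreducible lisse sheaves on $X$. Each $\scrG_a$ is pure of integer weight \cite[3.4.1]{De}. If the sum is empty, the limit is $-\infty$.

Otherwise let $w$ be the largest weight, and let $I$ index the $\scrG_a$ of weight $w$. For $b\in I$, the complex conjugate of the trace function of $\scrG_b$ is $q^{ew}$ times that of $\scrG_b^\vee$. The trace formula and Deligne's theorem \cite[3.3.1]{De} give
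\begin{equation}\label{E:orth}
q^{-e(w+D)}\sum_u|\tau_e(u)|^2=\sum_{a,b\in I}n_an_b\sum_\beta\beta^e+O(q^{-e/2}),
\end{equation}
where $q^D\beta$ runs, with multiplicity, over the Frobenius eigenvalues on $H^{2D}_c(X_{\FFbar_q},\scrG_a\otimes\scrG_b^\vee)$. By Poincar\'e duality each $\beta$ has absolute value $1$, and $\beta=1$ occurs if and only if $\Hom(\scrG_a,\scrG_b)\neq0$, that is, if and only if $a=b$. Hence \eqref{E:orth} is bounded in $e$, and its Ces\`aro mean is at least $\sum_{a\in I}n_a^2>0$. The limit superior is therefore $w+D$.
\end{proof}

\subsection{The operator norm}
Let $V\subseteq\AA^2_{\FF_q}$ be the complement of the zeros of a non-zero polynomial of degree at most $d$. Let $\scrF$ be an admissible sheaf of rank $r\geq1$ on $V$. For $x\in\FFbar_q$, put $V_x=\{y:(x,y)\in V\}\subseteq\AA^1_{\FFbar_q}$, and let $\scrF_x$ be the restriction of $\scrF$ to $V_x$. Let $M_e$ be the matrix indexed by $\FF_{q^e}\times\FF_{q^e}$ whose entries are the Frobenius traces of $\scrF$, with entry $0$ at points outside $V$.

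\begin{prop}\label{P:norm}
Suppose that there is a non-zero $\Phi\in\FF_q[x,x']$ with the following property: whenever $x,x'\in\FFbar_q$ and $\Phi(x,x')\neq0$, there is no non-zero homomorphism $\scrF_{x'}\to\scrF_x$ over $V_x\cap V_{x'}$. Then
\[
\norm{M_1}\leq2(4d+13)^4\,r\,q^{1/2}.
\]
\end{prop}
\begin{proof}
For $m\geq1$, define
\[
s_m(e)=\tr\big((M_eM_e^*)^m\big)\qquad\text{and}\qquad w_m=\limsup_{e\to\infty}\frac1e\log_qs_m(e).
\]
The monodromy is finite, so $M_e$ has an entry equal to $r$ for infinitely many $e$. Hence $w_m\geq0$.

\emph{Step 1: $w_m$ is an integer.} The number $s_m(e)$ is the sum of the squared absolute values of the entries of the alternating product $M_eM_e^*M_e\cdots$ with $m$ factors. Each entry is a sum over $m-1$ intermediate variables. Thus the entries form the trace function of $R\pi_!\scrG$, where $\pi\colon\AA^{m+1}\to\AA^2$ is a projection and $\scrG$ is a tensor product of pullbacks of $\scrF$ and $\scrF^\vee$, extended by zero. The sheaves $R^i\pi_!\scrG$ are mixed with integer weights \cite[3.3.1]{De}, so Lemma~\ref{L:integer} applies.

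\emph{Step 2: $w_1\leq2$ and $w_2\leq3$.} The first bound is trivial. The $(x,x')$ entry of $M_eM_e^*$ is the sum of the traces of $\scrF_x\otimes\scrF_{x'}^\vee$ over the $\FF_{q^e}$-points of $V_x\cap V_{x'}$. Suppose that $\Phi(x,x')\neq0$. Then this sheaf has no geometric invariants. As its monodromy is finite, it has no geometric coinvariants either, so its $H^2_c$ vanishes. By Deligne's theorem and Lemma~\ref{L:Betti}, the entry is $O_{d,r}(q^{e/2})$. There are $O_\Phi(q^e)$ remaining entries, each of size at most $r^2q^e$. Hence $s_2(e)\ll q^{3e}$.

\emph{Step 3: $w_m\leq m+1$.} The eigenvalues of $M_eM_e^*$ are non-negative. Therefore
\[
s_m(e)^2\leq s_{m-1}(e)s_{m+1}(e)\quad(m\geq2)\qquad\text{and}\qquad s_{2m}(e)\leq s_2(e)^m.
\]
The first inequality shows that the integers $w_{m+1}-w_m$ are non-decreasing. The second gives $w_{2m}\leq3m$, so none of these differences can be $2$ or more. Thus $w_m\leq w_1+m-1\leq m+1$.

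\emph{Step 4: the constant.} Let $W\subseteq\AA^{2m}$ be the set of $(x_1,y_1,\ldots,x_m,y_m)$ such that every $(x_a,y_a)$ and $(x_{a+1},y_a)$ lies in $V$, with indices taken modulo $m$. Then $s_m(e)$ is the sum over $W(\FF_{q^e})$ of the traces of an admissible sheaf of rank $r^{2m}$. Adjoining one variable for each of the $2m$ conditions embeds $W$ in $\AA^{4m}$, where it is cut out by $2m$ equations of degree at most $d+1$. By the trace formula and Lemma~\ref{L:Betti},
\[
s_m(e)=\sum_\alpha n_\alpha\alpha^e\quad(e\geq1),\qquad\sum_\alpha|n_\alpha|\leq2^{2m+1}(4d+13)^{8m}r^{2m},
\]
where the $\alpha$ are distinct non-zero complex numbers and the $n_\alpha$ are non-zero integers. Computing the radius of convergence of $\sum_es_m(e)X^e$ shows that $\max|\alpha|=q^{w_m}$. Hence
\[
\norm{M_1}^{2m}\leq s_m(1)\leq2^{2m+1}(4d+13)^{8m}r^{2m}q^{m+1}.
\]
Take $2m$-th roots and let $m\to\infty$.
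\end{proof}

\subsection{Restriction to lines}\label{SS:lines}
We return to the set-up of \S\ref{SS:setup}. For $i\neq j$, let $G_{ij}$ be the subgroup of $G$ generated by the inertia groups above the irreducible polynomials that involve both $T_i$ and $T_j$. Each $G_{ij}$ is normal in $G$, and together they generate $G^\circ$.

Fix a pair with $G_{ij}\neq1$. Write $T=(z,x,y)$, where $x=T_i$, $y=T_j$, and $z$ is the tuple of the other $n-2$ variables. The next lemma says that on a general line in the $y$-direction, $G_{ij}$ is generated by inertia at branch points that move with $x$.

\begin{lemma}\label{L:lines}
There is a non-zero $\Phi\in\OO_k[z,x,x']$, depending only on $\Delta$, $i$ and $j$, with the following property. Let $F$ be an algebraically closed field that is an $\OO$-algebra, and let $(z,x,x')\in F^n$ satisfy $\Phi(z,x,x')\neq0$. Then the curve $U_{z,x}=\{y:\Delta(z,x,y)\neq0\}\subseteq\AA^1_F$ is non-empty. Moreover, there is a set $\Sigma\subseteq\AA^1_F-U_{z,x}$, depending only on $(z,x)$, such that
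\begin{enumerate}
\item[(i)] $\Sigma\subseteq U_{z,x'}$;
\item[(ii)] the images in $G$ of all the inertia subgroups of $\pi_1(U_{z,x})$ above points of $\Sigma$ generate $G_{ij}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $c\Delta=\Delta_1\Delta_2$ in $\OO_k[T]$. Here $c\in\OO_k$ is non-zero, and $\Delta_1$ is the product of the irreducible factors of $\Delta$ that involve both $x$ and $y$. There is at least one such factor because $G_{ij}\neq1$. Let $R(z,x)$ be the product of $c$, the leading coefficient of $\Delta$ in $y$, and $\Res_y(\Delta,\partial\Delta/\partial y)$. It is non-zero since $\Delta$ is squarefree. Define
\[
\Phi=R(z,x)\,R(z,x')\,\Res_y\big(\Delta_1(z,x,y),\Delta(z,x',y)\big).
\]
Every irreducible factor of $\Delta_1(z,x,y)$ involves $x$, while $\Delta(z,x',y)$ does not. So the two polynomials are coprime and $\Phi\neq0$. Let $\Sigma$ be the set of roots of $\Delta_1(z,x,y)\in F[y]$. Then (i) holds.

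For (ii), let $W=\Spec\OO[z,x,1/R]$. It is an integral regular scheme on which $|G|$ is invertible. Over $W$, the scheme $\calU$ is the complement in $\PP^1_W$ of a divisor that is finite \'etale over $W$, and $\Delta_1=0$ is a union of components of this divisor. For a geometric point $w$ of $W$, let $N_w\subseteq G$ be the subgroup described in (ii); it is defined up to conjugacy.

Let $\widetilde W$ be the strict henselization at $w$, let $w_0$ be a geometric generic point of $\widetilde W$, and let $p\geq0$ be the characteristic of $w$. Grothendieck's specialization theorem \cite[XIII, \S2]{SGA} says that the maps
\[
\pi_1(\calU_w)\to\pi_1(\calU_{\widetilde W})\leftarrow\pi_1(\calU_{w_0})
\]
induce isomorphisms of maximal prime-to-$p$ quotients, and that these match the conjugacy classes of inertia subgroups along each section of the divisor. Since $p\nmid|G|$, the groups $N_w$ and $N_{w_0}$ are conjugate.

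It remains to compute $N_{w_0}$. Let $F_0$ be an algebraic closure of $k(z,x)$. The places of $LF_0$ above the roots of $\Delta_1$ restrict to exactly the places of $L$ above the irreducible factors of $\Delta_1$. Restriction preserves their inertia groups, because the constant field extension $F_0(y)/k(z,x)(y)$ is unramified. So $N_{w_0}=G_{ij}$. This group is normal, and hence $N_w=G_{ij}$ for all $w$.
\end{proof}

We fix a non-zero coefficient $h\in\OO_k[z]$ of $\Phi$, viewed as a polynomial in $x$ and $x'$. When $n=2$ it is a constant.

\section{Proof of the main version}\label{S:proof}

\subsection{Proof of Theorem~\ref{T:Cheb}}
Let $\pi$ be a representation with character $\chi$. Some $G_{ij}$ acts non-trivially on $\pi$. Since $G_{ij}$ is normal and $\pi$ is irreducible, $G_{ij}$ fixes no non-zero vector. Write $t=(z,x,y)$ as in \S\ref{SS:lines}, and condition on $z$.

By Lemma~\ref{L:basic}(i), the values of $z$ with $h(z)=0$ contribute $O(\eta\chi(1)^2|\calP|^2)$. Now fix $z$ with $h(z)\neq0$. Let $\calP'$ be the set of $\p\in\calP$ at which $z$ is integral and $h(z)$ is a unit. By Lemma~\ref{L:basic}(ii), the sum of $\chi_\p(t)$ over $\calP-\calP'$ is $O(\chi(1)\log B/\log Q)$, which is acceptable.

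Take $\p\in\calP'$. Let $V\subseteq\AA^2_{\FF_\p}$ be the fiber of $\calU$ over $z\bmod\p$, and let $\scrF$ be the sheaf on $V$ given by $\pi\circ\rho$. It is admissible because $\p\nmid|G|$. We check the hypothesis of Proposition~\ref{P:norm} for the non-zero polynomial $\Phi(z,x,x')\bmod\p$.

Suppose that it does not vanish at $(x,x')$, and let $\Sigma$ be as in Lemma~\ref{L:lines}. By part (i) of that lemma, the inertia groups above $\Sigma$ act trivially on $\scrF_{x'}$. They therefore fix the image of any homomorphism $\scrF_{x'}\to\scrF_x$. By part (ii), this image is fixed by $G_{ij}$, so it is zero.

Proposition~\ref{P:norm} now shows that the matrix
\[
M_\p(x,y)=\chi_\p(z,x,y)/\chi(1)
\]
has norm $O(Q^{1/2})$, with a constant depending only on $\deg\Delta$. Its entries have absolute value at most $1$. Apply Proposition~\ref{P:sieve} to $\calP'$ and average over $z$.\qed

\subsection{Proof of Theorem~\ref{T:main}}
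We may assume that $|G|\leq\eta^{-1/2}$, since otherwise the bound is trivial. The field $k$ has at most $B^{O(1)}$ elements of height at most $B$. So $\log(1/\eta)\ll\log B$, and hence $\log|G|\ll\log B$.

For $g\in G$, put $\delta_g=|C\cap gG^\circ|/|G^\circ|$. Define a class function by
\[
\phi(g)=\begin{cases}1&\text{if }g\in C,\\ -\delta_g/(1-\delta_g)&\text{if }g\notin C.\end{cases}
\]
On the coset $gG^\circ$ it has mean $0$ and mean square $\delta_g/(1-\delta_g)$. Thus $\phi=\sum_\chi c_\chi\chi$, where only characters as in Theorem~\ref{T:Cheb} occur, and $\sum_\chi|c_\chi|^2\leq1/(1-\delta)$. By Cauchy--Schwarz,
\begin{equation}\label{E:coeff}
\Big(\sum_\chi|c_\chi|\chi(1)\Big)^2\leq\frac{|G|}{1-\delta}.
\end{equation}

Let $Q=c_1\eta^{-1/2}\log B$, where $c_1$ is a large constant, and let $\calP$ consist of all maximal ideals of $\OO$ with $Q<N(\p)\leq2Q$. By the prime ideal theorem, $\OO_k$ has $\asymp Q/\log Q$ primes in this range. Of these, $O(\log B/\log Q)$ lie in $S$ or divide $|G|$. By Lemma~\ref{L:basic}(ii), for each value $t\in U(k)$ only $O(\log B/\log Q)$ of the others fail to be good. Since $Q\geq c_1\log B$, we can fix $c_1$ so that $|\calP|\asymp Q/\log Q$, and so that at least half of $\calP$ is good for each such $t$.

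If $G_t\subseteq C$, then $\phi_\p(t)$ is $1$ at the good primes and $0$ at the others. So $\sum_{\p\in\calP}\phi_\p(t)\geq|\calP|/2$. The inequalities of Chebyshev and Minkowski, together with Theorem~\ref{T:Cheb} and \eqref{E:coeff}, give
\[
\Pr\big(t\in U(k),\ G_t\subseteq C\big)\leq\frac{4}{|\calP|^2}\,\EE\Big|\sum_{\p\in\calP}\phi_\p(t)\Big|^2
\ll\frac{|G|}{1-\delta}\Big(\frac{\log Q}{Q}+\eta Q+\frac{(\log B)^2}{Q}\Big).
\]
As $\log Q\ll\log B$, each of the three terms is $O(\eta^{1/2}\log B)$.\qed

\subsection{Proof of Theorem~\ref{T:sharp}}
Choose $\Delta$ so that $f$ is defined and separable on $U$. By Lemma~\ref{L:basic}(i), a proportion $O(1/K)$ of $\calA$ lies outside $U(k)$.

Let $k'=L\cap\kbar$. Every $G_t$ surjects onto $\Gal(k'/k)=G/G^g$, so $G_t=G$ if and only if $G_t\cap G^g=G^g$. The group $G_t\cap G^g$ is the specialization at $t$ of $\Gal(L/k'(T))=G^g$. Passing from $k$ to $k'$ changes neither $G^\circ$ nor the heights, and $\calA$ is still a set of the form \eqref{E:A}. We may therefore assume that $G=G^g=G^\circ$.

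For a proper subgroup $J$ of $G$, the set $C=\bigcup_{g}gJg^{-1}$ is a proper subset of $G$ by Jordan's lemma, so $\delta<1$. Apply Theorem~\ref{T:main} with $\eta=1/K$ and sum over $J$.\qed

\section{Arbitrary polynomials}\label{S:general}
We now prove Theorem~\ref{T:general}. The conjugates of a subgroup $J\not\supseteq G^\circ$ may cover a whole coset of $G^\circ$, so Theorem~\ref{T:main} need not apply. We replace the sieve by the following uniform form of the determinant method. It is due to Castryck, Cluckers, Dittmann and Nguyen \cite{CCDN} over $\QQ$, and to Paredes and Sasyk \cite[Theorem~1.8]{PS} in general.

\begin{thm}\label{T:det}
An integral curve of degree $d$ in $\PP^2_k$ has $O_k(d^4X^{2[k:\QQ]/d})$ rational points of absolute height at most $X$, for all $X\geq1$.
\end{thm}

For each subgroup $J$ of $G$, choose a generator of $L^J/k(T)$ that is integral over $k[T]$. Let $g_J\in k[T][\xi]$ be its minimal polynomial. Choose $\Delta$ so that $f$ and all the $g_J$ are defined and separable on $U$. The roots of $g_J$ then form the $\pi_1(U)$-set $G/J$. In particular, if $t\in U(k)$ and $G_t$ is conjugate to $J$, then $g_J(\xi,t)$ has a root in $k$.

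So it suffices to fix $J\not\supseteq G^\circ$ and bound the probability that $g=g_J$ acquires a root. Put $m=[G:J]$. Choose $i\neq j$ with $G_{ij}\not\subseteq J$, and write $t=(z,x,y)$ as in \S\ref{SS:lines}. At a cost of $O(1/K)$, we may condition on a value of $z$ with $h(z)\neq0$. Define
\[
\calE=\{(x,y)\in A_i\times A_j:g(\xi,z,x,y)\text{ has a root in }k\}.
\]
The constants $c_2,c_3$ and the implicit constants below depend only on $f$ and $k$.

\begin{lemma}\label{L:common}
Let $s\geq2$, and let $x_1,\ldots,x_s\in A_i$ satisfy $\Phi(z,x_a,x_b)\neq0$ for all $a\neq b$. The number of $y\in A_j$ with $(x_a,y)\in\calE$ for every $a$ is at most $c_2^sB^{c_2s/2^s}$.
\end{lemma}
\begin{proof}
First treat $y$ as a variable. For each $a$, let $\xi_a\in\overline{k(y)}$ be any one of the $m$ distinct roots of $g(\xi,z,x_a,y)$, and let $\Sigma_a$ be the set given by Lemma~\ref{L:lines}. The normal subgroup $G_{ij}$ is not contained in $J$, so it has no fixed point on $G/J$. Hence $\kbar(y,\xi_a)/\kbar(y)$ is ramified above some point of $\Sigma_a$. For $b\neq a$, the extension $\kbar(y,\xi_b)/\kbar(y)$ is unramified above $\Sigma_a$. So $\xi_a$ does not lie in the compositum of these other fields, and therefore
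\begin{equation}\label{E:degree}
[\kbar(y,\xi_1,\ldots,\xi_s):\kbar(y)]\geq2^s.
\end{equation}

Choose integers $1\leq u_a\leq m^{2s}$ such that the $m^s$ possible sums $\sum_au_a\xi_a$ are distinct. This can be done since fewer than $m^{2s}$ hyperplanes have to be avoided. Each sum then generates the corresponding field in \eqref{E:degree}. Put
\[
F(\xi,y)=\prod_{(\xi_1,\ldots,\xi_s)}\Big(\xi-\sum_au_a\xi_a\Big)\in k[\xi,y].
\]
By \eqref{E:degree}, every irreducible factor of $F$ has degree at least $2^s$. Each $\xi_a/y^{\deg g}$ is integral at $y=\infty$, where $\deg g$ is the total degree. So $F$ has total degree at most $m^s\deg g$.

Now take $y\in A_j$ with every $(x_a,y)\in\calE$. Each $g(\xi,z,x_a,y)$ has a root $\theta_a\in k$, and $H(\theta_a)\leq B^{O(1)}$. The number $\theta=\sum_au_a\theta_a$ satisfies $F(\theta,y)=0$ and
\[
H(\theta)\leq sm^{2s}\prod_aH(\theta_a)\leq B^{O(s)}.
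\]
Thus $[\theta:y:1]$ is a rational point of height at most $B^{O(s)}$ on the projective closure of $F=0$. Applying Theorem~\ref{T:det} to each irreducible component bounds the number of such points by $O(m^{4s}B^{O(s/2^s)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
We use the counting argument of K\H{o}v\'ari, S\'os and Tur\'an. Let $\epsilon$ be the density of $\calE$ in $A_i\times A_j$. Choose $x_1,\ldots,x_s\in A_i$ and $y\in A_j$ uniformly and independently. By H\"older's inequality, $\epsilon^s$ is at most the probability that every $(x_a,y)$ lies in $\calE$.

Since $h(z)\neq0$, Lemma~\ref{L:basic}(i) shows that the hypothesis of Lemma~\ref{L:common} fails with probability $O(s^2/K)$. Hence $\epsilon^s\leq c_3^sK^{-1}B^{c_2s/2^s}$, that is,
\[
\epsilon\leq c_3K^{-1/s}B^{c_2/2^s}.
\]
Let $s\geq2$ be the least integer with $2^s/s\geq2c_2\log B/\log K$. Then $\epsilon\leq c_3K^{-1/(2s)}$ and $s\ll\log\lambda$. Average over $z$ and sum over $J$.
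\end{proof}

\section{Elliptic curves}\label{S:EC}
To prove Theorem~\ref{T:EC} we follow the reduction in \cite[\S7]{Zy}, with Theorem~\ref{T:main} in place of the bounds for boxes. We need four known facts.
\begin{enumerate}
\item[(a)] For each prime $\ell\geq17$, the geometric Galois group of $k(T)(E[\ell])/k(T)$ is $\SL_2(\FF_\ell)$ \cite[proof of Proposition~7.2]{Zy}.
\item[(b)] For $\ell\geq5$ there are conjugation-stable sets $C_1,C_2,C_3\subseteq\GL_2(\FF_\ell)$ such that any subgroup meeting all three contains $\SL_2(\FF_\ell)$ \cite[Proposition~19]{Se1}. Each $C_\nu$ has density at least $1/2-O(1/\ell)$ in every coset of $\SL_2(\FF_\ell)$ \cite[Lemma~7.3]{Zy}.
\item[(c)] There is a positive integer $M$, which may be replaced by any multiple, with the following property. Suppose that $E_t$ and $E$ have the same Galois image modulo $M$, and that the image for $E_t$ modulo $\ell$ contains $\SL_2(\FF_\ell)$ for all primes $\ell\nmid M$. Then $\rho_{E_t}(\Gal(\kbar/k^{\rm ab}))=[\calH_E,\calH_E]$ \cite[Lemma~7.6 and proof of Proposition~7.9]{Zy}.
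\item[(d)] There are absolute constants $c_0,\gamma_0$ with the following property. If an elliptic curve over $k$ has no complex multiplication and has $j$-invariant $j$, then its image modulo $\ell$ contains $\SL_2(\FF_\ell)$ for all $\ell>c_0\max\{[k:\QQ],\log H(j)\}^{\gamma_0}$ (Masser and W\"ustholz \cite{MW}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:EC}]
Let $\Delta\in\OO_k[T]$ be the product of the distinct irreducible factors of $D$. Choose $S$ so that the Weierstrass equation defines an elliptic curve over $\OO_{k,S}[T,1/\Delta]$. We discard the proportion $O(1/K)$ of $t\in\calA$ with $\Delta(t)=0$.

A division field of $E$ can ramify only at factors of $\Delta$, and these are all mixed. So each division field has $G^\circ=G^g$. Choose $M$ as in (c), and enlarge it so that every prime $\ell\nmid M$ satisfies $\ell\geq17$ and the densities in (b) are at least $1/3$. By Theorem~\ref{T:sharp}, the curves $E_t$ and $E$ have the same image modulo $M$ for all but a proportion $O(K^{-1/2}\log B)$ of $\calA$.

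Now take $\ell\nmid M$, and let $G\subseteq\GL_2(\FF_\ell)$ be the Galois image for $E$. By (a), we have $G^\circ=\SL_2(\FF_\ell)$. In particular $\ell$ divides $|G|$, so the set-up of \S\ref{SS:setup} applies with the same $\Delta$ and $S$ for every $\ell$. If $G_t\not\supseteq\SL_2(\FF_\ell)$, then by (b) we have $G_t\subseteq G-C_\nu$ for some $\nu$. Each of these three sets has $\delta\leq2/3$. Theorem~\ref{T:main} gives
\begin{equation}\label{E:ell}
\Pr\big(G_t\not\supseteq\SL_2(\FF_\ell)\big)\ll_{E,k}\ell^4K^{-1/2}\log B,
\end{equation}
uniformly in $\ell$.

For $t\in\calA$ we have $\log H(j(E_t))\ll\log B$. Suppose that the image for $E_t$ fails to contain $\SL_2(\FF_\ell)$ for some $\ell\nmid M$. If $E_t$ has no complex multiplication, then $\ell\ll(\log B)^{\gamma_0}$ by (d). If it has complex multiplication, then all its images are solvable, so the failure already occurs at the least prime not dividing $M$. It is therefore enough to sum \eqref{E:ell} over $\ell\ll(\log B)^{\gamma_0}$. By (c), this proves the first assertion with $\gamma=5\gamma_0+1$.

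Finally let $k=\QQ$. The determinant of $\rho_{E_t}$ is the cyclotomic character. It is surjective, and by the Kronecker--Weber theorem its kernel is $\Gal(\Qbar/\QQ^{\rm ab})$. Hence
\[
\big[\calH_E:\rho_{E_t}(\Gal(\Qbar/\QQ))\big]=\big[\calH_E\cap\SL_2(\Zhat):\rho_{E_t}(\Gal(\Qbar/\QQ^{\rm ab}))\big],
\]
and the second assertion follows from the first.
\end{proof}

\end{document}
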